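\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newenvironment{example}[1]{\medskip\noindent\textbf{#1}\ \itshape}{\par\medskip}

\begin{document}
\title{Gaussian Fluctuations in Random Traveling Salesman and Assignment Problems with Many Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves a central limit theorem for the optimal value of the traveling salesman, assignment, and perfect matching problems with i.i.d.\ edge weights. We treat each vertex as an auction with many bidders, so that the weight distribution matters only through its tail index $\xi$ and two normalizing constants. Under a mild smoothness condition, the limit is normal for every $\xi<1/2$, and its variance depends on the distribution only through $\xi$. This covers the mean-field traveling salesman problem with uniform costs and the assignment problem with Gaussian weights. As an application, we obtain asymptotically exact confidence intervals from a fixed number of solved instances.
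\end{abstract}

\section{Introduction}

This paper studies the fluctuations of three classical optimization problems with random data: the traveling salesman problem (TSP) and the perfect matching problem on the complete graph, and the assignment problem on the complete bipartite graph. The edge weights are independent and identically distributed (i.i.d.), and the number of vertices diverges. The first-order behavior of these problems is well understood. With uniform costs, the cost of the optimal assignment converges to $\pi^2/6$ \citep{aldous2001}, and the length of the optimal tour converges to about $2.0415$ \citep{wastlund2010}. The fluctuations have long been expected to be Gaussian. To our knowledge, this has been proved only recently, and only for the assignment problem with uniform costs \citep{mordant2026}.

We prove that the fluctuations are Gaussian in all three problems, and for weights in all three extreme value (EV) domains of attraction. In particular, if $\ell_n$ is the length of the shortest tour through $n$ cities with i.i.d.\ uniform distances, then
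\[
\sqrt n\,(\ell_n-\E\ell_n)~\overset{d}{\to}~N(0,\sigma^2)\quad\text{for some }\sigma\in(0,\infty).
\]
For the assignment problem with standard normal weights, the optimal value is asymptotically normal, with variance asymptotic to a constant times $n/\log n$.

Our approach starts from the many-bidder asymptotics of \citet{bugniwang}. They use the fact that the top valuations in a large auction are, up to location and scale, a known function $H_\xi$ of Poisson arrival times, and they remove the location and scale by self-normalization. In our problems, each vertex is an auction in which about $n$ edges bid, and we take the arrival times as the primitive variables. This has two benefits. First, the optimizer can be approximated by a local rule that depends on the distribution only through $\xi$. Second, the derivative of a normalized weight with respect to the \emph{logarithm} of its arrival time is of order one, whatever the distribution. A Poincar\'e inequality in these coordinates is therefore sharp up to a constant. It converts an approximation of the optimizer that errs on $o(n)$ edges into an approximation of the normalized value that errs by $o(\sqrt n)$.

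We proceed as follows. After discussing earlier work, Section \ref{sec:setup} sets out the framework. Section \ref{sec:main} states the central limit theorem and the steps that lead to it. Section \ref{sec:application} applies it to inference, and Section \ref{sec:conclusion} closes with what remains open. All proofs are in the appendix.

\subsection{Related literature}

The limiting values were predicted by \citet{mezard1985} and \citet{krauth1989}. \citet{aldous2001} proves the prediction for the assignment problem by passing to a Poisson tree, and shows that nearly optimal assignments are close to the optimal one. \citet{frieze2004} shows that the optimal tour and the optimal 2-factor have the same first-order cost, and \citet{wastlund2010} identifies that cost. \citet{wastlund2012} and \citet{larsson2021} treat matchings whose cost distribution vanishes like a power at zero. \citet{mordantsegers} and \citet{lifshits} obtain first-order results for Gaussian and other unbounded weights.

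Less is known about fluctuations. \citet{talagrand1995} gives concentration bounds, and \citet{chatterjee2019} gives lower bounds. \citet{wastlund2005} computes the variance of the assignment problem with exponential costs, and \citet{malatesta2019} study the fluctuations of matchings by the replica method. \citet{cao2021} proves central limit theorems for sparse problems, including diluted matching, in which vertices may be left unmatched at a fixed penalty. His result does not reach the perfect matching problem. The closest work is the preprint of \citet{mordant2026}, which proves the central limit theorem for the assignment problem with uniform costs through an exact change of variables for the dual potentials. We do not claim that case as new. Our proof uses no exact formulas, and this is what lets it cover tours and general weights.

Several of our tools are borrowed. The recursion in Section \ref{sec:limit} is the cavity equation, and the counting argument for its convergence is in the spirit of \citet{wastlund2012} and \citet{salez2013}. The slack in the proof of Lemma \ref{lem:stable} comes from \citet{aldous2001}. Our addition is a stability bound that is uniform in the dilution. Lemma \ref{lem:step} combines the rotations of \citet{posa1976} with a union bound over sparse subgraphs, as in \citet{krivelevich2016}. Finally, approximating martingale increments by local ones follows \citet{kestenlee}.

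\section{Asymptotic framework with many vertices}\label{sec:setup}

We consider three problems, each defined by a host graph and a family of \emph{solutions}:
\begin{enumerate}[(i)]
\item assignment, where the solutions are the perfect matchings of $K_{n,n}$;
\item matching, where they are the perfect matchings of $K_n$, with $n$ even;
\item the TSP, where they are the Hamilton cycles of $K_n$.
\end{enumerate}
Every vertex has degree $d$ in every solution, with $d=1$ in (i)--(ii) and $d=2$ in (iii). All solutions of a problem have the same number of edges, which is at most $n$. The edges carry i.i.d.\ weights $W_e$ with distribution $F$, and the object of interest is
\[
L_n~\equiv~\max_{\pi}\ \sum_{e\in\pi}W_e ,
\]
where $\pi$ ranges over the solutions. Cost minimization corresponds to taking $W_e$ to be minus the cost. Let $Q(u)\equiv F^{-1}(1-u)$.

\begin{assumption}\label{ass:F}
$Q$ is continuously differentiable on $(0,1)$, and $q(u)\equiv-u(1-u)Q'(u)$ is positive on $(0,1)$ and bounded on $[1/2,1)$. For some $\xi<1/2$ and all $x>0$, $q(xu)/q(u)\to x^{-\xi}$ as $u\downarrow0$. If $\xi=0$, then $q$ is monotone near zero.
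\end{assumption}

This is a differentiable version of the condition that $F$ lies in the domain of attraction with tail index $\xi$. It holds with $\xi=-1$ for uniform and exponential costs, and with $\xi=-\theta$ when the cost is the $\theta$-th power of a uniform variable. It holds with $\xi=0$ for normal, exponential, and log-normal weights, and with $\xi>0$ for Pareto weights with finite variance. It implies that $\E W_e^2<\infty$. For $\xi>1/2$, the variance of $L_n$ is infinite.

Write $W_e=Q(x_e/n)$, where the $x_e$ are i.i.d.\ uniform on $(0,n)$. We call $x_e$ the \emph{rank} of $e$, as about $x_e$ edges at either endpoint are heavier. Let $\Gamma_R$ be the graph of edges with rank below $R$, and define
\[
a_n\equiv q(1/n),\qquad h_n(x)\equiv\frac{Q(x/n)-Q(1/n)}{a_n},\qquad \omega_n(x)\equiv\frac{q(x/n)}{a_n}=-x\Big(1-\frac xn\Big)h_n'(x).
\]
The function $h_n$ is decreasing, with $h_n(1)=0$. Let $\pi_n$ be the optimal solution, which is almost surely unique, and let $f_n\equiv\sum_{e\in\pi_n}h_n(x_e)$. Since all solutions have the same size, $L_n-\E L_n=a_n(f_n-\E f_n)$.

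Let $H_\xi(x)\equiv(x^{-\xi}-1)/\xi$, with $H_0(x)\equiv-\log x$. Let $T_R$ be the random tree with root $o$ in which, independently for each vertex, the edges to its children have ranks given by a unit-rate Poisson process on $(0,R)$. The next result is standard. It is the graph counterpart of Lemma 2.1 in \citet{bugniwang}.

\begin{lemma}\label{lem:ev}
Under Assumption \ref{ass:F}, $\omega_n(x)\to x^{-\xi}$ and $h_n(x)\to H_\xi(x)$ locally uniformly on $(0,\infty)$. For fixed $R$ and $r$, the ball of radius $r$ around a uniformly chosen vertex of $\Gamma_R$, with its ranks, converges in total variation to the corresponding ball of $T_R$.
\end{lemma}

\begin{example}{Running Example.}
Consider the TSP with distances uniform on $[0,1]$. Then $Q(u)=-u$, $\xi=-1$, and $a_n\sim1/n$. The rank of an edge is $n$ times its length, and $L_n=-\ell_n$.
\end{example}

\section{Fluctuations of the optimal value}\label{sec:main}

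Our main result is the following.

\begin{theorem}\label{thm:clt}
Let Assumption \ref{ass:F} hold. For each of the three problems, there is $\sigma\in(0,\infty)$, depending only on the problem and on $\xi$, such that as $n\to\infty$,
\begin{enumerate}
\item $\Var(L_n)/(na_n^2)~\to~\sigma^2$,
\item $(L_n-\E L_n)/(a_n\sqrt n)~\overset{d}{\to}~N(0,\sigma^2)$.
\end{enumerate}
\end{theorem}

For normal weights, $a_n\sim(2\log n)^{-1/2}$, and so $\Var(L_n)\sim\sigma^2n/(2\log n)$. For the assignment problem with exponential costs, \citet{wastlund2005} shows that $n\Var(L_n)\to4(\zeta(2)-\zeta(3))$. This is therefore the value of $\sigma^2$ in every assignment problem with $\xi=-1$.

The next three subsections give the steps of the proof. Assumption \ref{ass:F} is maintained throughout. The letters $C$ and $c$ denote positive constants that may depend on $F$ and the problem, but not on $n$ or $R$ unless we say so.

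\subsection{The limiting problem}\label{sec:limit}

Fix $R\ge3$, and give each edge of $T_R$ the \emph{gain} $w_e\equiv H_\xi(x_e)-H_\xi(R)>0$. The gains of the edges to the children of a vertex form a Poisson process. Its intensity $\mu$ has mass $R$ and a positive density on $(0,\bar w)$, where $\bar w\equiv H_\xi(0+)-H_\xi(R)\le\infty$.

Each vertex $v$ auctions $d$ units to its edges. It quotes to edge $e$ the \emph{price} $X_{v,e}$ set by the competing bids:
\begin{equation}\label{eq:rec}
X_{v,e}~=~\Big[\,d\text{-th largest of }\big\{w_{e'}-X_{u,e'}:\ e'=\{v,u\}\ne e\big\}\Big]_+ ,
\end{equation}
with $X_{v,e}=0$ if there are fewer than $d$ competitors. Let $X^{(r)}$ be the $r$-th iterate of \eqref{eq:rec}, starting from $X^{(0)}=0$.

\begin{lemma}\label{lem:prices}
Almost surely, $X^{(r)}$ converges to a solution $X$ of \eqref{eq:rec}. Call $w_e-X_{u,e}$ the bid of $e=\{u,v\}$ at $v$, and let
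\[
M^*~\equiv~\{e=\{u,v\}:\ w_e>X_{u,e}+X_{v,e}\}.
\]
Then:
\begin{enumerate}
\item the edges of $M^*$ at $v$ are those whose bids at $v$ are positive and among the $d$ highest;
\item the root has fewer than $d$ edges in $M^*$ with probability at most $C\log R/R$.
\end{enumerate}
\end{lemma}

A random rooted graph with marks is \emph{unimodular} if it obeys the mass transport principle: under any nonnegative rule that does not depend on the labeling or on the root, the root sends as much mass as it receives, in expectation. Local limits of finite graphs with a uniformly chosen root are unimodular \citep{aldouslyons}.

The next result shows that an edge set with nearly the gain of $M^*$ nearly equals $M^*$. It is essential that the bound does not deteriorate as $R\to\infty$.

\begin{lemma}\label{lem:stable}
Let $M'$ be a random set of edges of $T_R$ with all degrees at most $d$, such that $(T_R,M')$ is unimodular. Let
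\[
\Delta(M')~\equiv~\E\sum_{e\ni o}w_e\big(1[e\in M^*]-1[e\in M']\big).
\]
Then $\Delta(M')\ge0$ and, for all $s>0$ and $\ell\in\mathbb N$,
\[
\P(M'\text{ and }M^*\text{ differ at }o)~\le~\frac2\ell+9\ell\Big(\kappa(R,s)+\frac{\Delta(M')}{s}\Big),
\]
where $\kappa$ does not depend on $M'$ and $\lim_{s\downarrow0}\limsup_{R\to\infty}\kappa(R,s)=0$.
\end{lemma}

\subsection{Local approximation of the optimizer}

A \emph{partial solution} is a subset of a solution, and its \emph{deficiency} is the number of edges that it lacks. Partial solutions can be completed cheaply, even when they are chosen after the weights are seen.

\begin{lemma}\label{lem:repair}
Let $p>1$ satisfy $p\xi<1$. There are variables $Z_n\ge0$ with $\E Z_n\le C$, and events $\mathcal G_n$ with $\P(\mathcal G_n^c)=O(n^{-A})$ for every $A$, such that the following holds on $\mathcal G_n$. For every $R\in[3,n]$ and every partial solution $S\subseteq\Gamma_R$ with deficiency $m\ge1$,
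\[
f_n~\ge~\sum_{e\in S}h_n(x_e)-Cm\Big\{\Big(\frac{n(1+Z_n)}{m}\Big)^{1/p}+|h_n(4\log^2R)|\Big\}.
\]
\end{lemma}

Let $M_n^{R,r}$ be the set of edges $e=\{u,v\}$ of $\Gamma_R$ whose $r$-neighborhood in $\Gamma_R$ is a tree and that satisfy $w_e>X^{(r)}_{u,e}+X^{(r)}_{v,e}$. Here the gains are again $H_\xi(x_e)-H_\xi(R)$, and so this set depends on $F$ only through $\xi$. Lemmas \ref{lem:stable} and \ref{lem:repair} yield the following.

\begin{theorem}\label{thm:local}
For each of the three problems,
\[
\lim_{R\to\infty}\ \limsup_{r\to\infty}\ \limsup_{n\to\infty}\ \frac1n\E\big|\pi_n\,\triangle\,M_n^{R,r}\big|~=~0 .
\]
\end{theorem}

\begin{example}{Running Example, continued.}
Being a tour is a global property. Nonetheless, all but a small fraction of the edges of the shortest tour can be identified by inspecting bounded neighborhoods of short edges.
\end{example}

\subsection{From the optimizer to the optimal value}

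Hardy's inequality \citep[Theorem 328]{hlp} states that $\int_0^\infty(\int_u^\infty\phi)^2du\le4\int_0^\infty u^2\phi(u)^2du$ for $\phi\ge0$. Apply it on each half of $(0,n)$. For locally absolutely continuous $g$ and $x$ uniform on $(0,n)$, we obtain
\begin{equation}\label{eq:hardy}
\Var g(x)~\le~\E\big(g(x)-g(n/2)\big)^2~\le~16\,\E\big[x^2(1-x/n)^2g'(x)^2\big].
\end{equation}
By the envelope theorem, $x_e(1-x_e/n)\,\partial f_n/\partial x_e=-\omega_n(x_e)1[e\in\pi_n]$ almost everywhere. Thus, \eqref{eq:hardy} charges only the edges of the optimizer, and charges each by $\omega_n(x_e)^2$. These charges are uniformly integrable.

\begin{lemma}\label{lem:ui}
There is $\gamma>0$ such that $\E\sum_{e\in\pi_n}\omega_n(x_e)^{2+\gamma}\le Cn$ for all large $n$.
\end{lemma}

To prove Theorem \ref{thm:clt}, we reveal the ranks one at a time. In each martingale increment, we replace $1[e\in\pi_n]$ by its local approximation. By \eqref{eq:hardy}, Theorem \ref{thm:local}, and Lemma \ref{lem:ui}, the total error has variance $o(n)$. The martingale central limit theorem then applies to the local increments.

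\section{Application to inference from few instances}\label{sec:application}

Suppose that we observe the optimal values of $J\ge2$ independent instances with the same $n$ and $F$. For example, these may be the total surpluses of $J$ large assignment markets with i.i.d.\ match values. We do not know $n$, $F$, or $\xi$, and $J$ is fixed. As in \citet{bugniwang}, self-normalization removes the unknown constants. Here it also removes $\xi$. Let $\bar L$ and $\hat s$ be the sample mean and standard deviation of the $J$ values, and let $t_{J-1,1-\alpha/2}$ be the $(1-\alpha/2)$-quantile of the Student distribution with $J-1$ degrees of freedom.

\begin{corollary}\label{cor:t}
Under Assumption \ref{ass:F}, as $n\to\infty$,
\[
\P\big(|\bar L-\E L_n|\le t_{J-1,1-\alpha/2}\,\hat s/\sqrt J\big)~\to~1-\alpha .
\]
\end{corollary}

\begin{example}{Running Example, continued.}
By Theorem \ref{thm:clt}, $\sqrt n(\ell_n-\E\ell_n)$ has a nondegenerate normal limit. Two solved instances thus suffice for an asymptotically exact confidence interval for $\E\ell_n$, whose length is of order $n^{-1/2}$.
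\end{example}

\section{Conclusions}\label{sec:conclusion}

This paper establishes Gaussian fluctuations for the random traveling salesman, assignment, and matching problems. The proof describes the weights by their ranks, in which the optimizer is locally determined and a Poincar\'e inequality is sharp in order.

Three questions remain open. We obtain no rate of convergence. We center at the mean, and do not bound its distance from the first-order limit. Finally, we have a closed form for $\sigma^2$ only in the assignment problem with $\xi=-1$.

\appendix
\section{Appendix}

Section \ref{sec:proofs} proves the results stated above, and Section \ref{sec:aux} supplies three auxiliary lemmas. We write $\xi_\pm\equiv\max\{\pm\xi,0\}$, and take $n$ to be large throughout.

\subsection{Proofs of results in the main text}\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{lem:ev}]
The claim about $\omega_n$ is the uniform convergence theorem for regularly varying functions \citep[Theorem 1.5.2]{bgt}. The claim about $h_n$ follows from
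\begin{equation}\label{eq:hint}
h_n(x)~=~-\int_1^x\frac{\omega_n(t)}{t(1-t/n)}\,dt .
\end{equation}
In $\Gamma_R$, each host edge is present independently with probability $R/n$, and present edges have uniform ranks on $(0,R)$. The last claim is then the usual Poisson approximation of breadth-first search.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:prices}]
\underline{Convergence}. Consider first the prices that vertices quote to the edges leading to their parents. The recursion \eqref{eq:rec} is continuous and order reversing, and $X^{(0)}$ is minimal. Hence, the even iterates increase to a limit $X^-$, and the odd iterates decrease to a limit $X^+\ge X^-$. Applying \eqref{eq:rec} to the children's values of $X^\mp$ gives the parent's value of $X^\pm$.

Let $N^\pm$ be the number of children of the root whose gain exceeds their value of $X^\pm$. This is a Poisson variable with mean $\E\mu((X^\pm,\infty))$. With $\tilde X^\pm$ an independent copy of $X^\pm$,
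\begin{align*}
\E\min\{d,N^-\}~&\overset{(1)}{=}~\int\P(w-\tilde X^->X^+)\,\mu(dw)\\
&\overset{(2)}{=}~\int\P(w-\tilde X^+>X^-)\,\mu(dw)~\overset{(3)}{=}~\E\min\{d,N^+\}.
\end{align*}
Here (1) and (3) hold by the Mecke formula: a bid is positive and among the $d$ highest exactly when it exceeds the positive part of the $d$-th highest of the others, and ties have probability zero. Equality (2) holds by symmetry.

Hence $N^+$ and $N^-$ have the same mean, and so $\E\mu((X^-,X^+])=0$. As $X^+<\bar w$ and $\mu$ has a positive density on $(0,\bar w)$, we get $X^+=X^-$ almost surely. The prices quoted to children then converge by induction on the distance from the root.

\underline{Part 1}. An edge $e\ni v$ is in $M^*$ if and only if its bid at $v$ exceeds $X_{v,e}$. By \eqref{eq:rec}, this is the stated condition.

\underline{Part 2}. The number of positive bids at the root is Poisson with mean $\lambda\equiv\E\mu((X,\infty))$, where $X$ is the price quoted by a child. Let $\delta_R$ be the probability that this number is below $d$. By \eqref{eq:rec}, $\P(X=0)=\delta_R$, and so $\lambda\ge R\delta_R$. Therefore,
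\[
e^{-\lambda}~\le~\delta_R~\le~(1+\lambda)e^{-\lambda}~\le~2e^{-R\delta_R/2}.
\]
This gives $\delta_R\le C\log R/R$. It also shows that $\lambda\to\infty$ as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stable}]
At a vertex $v$, number the edges in decreasing order of their bids $Y_1>Y_2>\cdots$. Let $y_i\equiv(Y_i)_+$, with $y_i=0$ if there is no $i$-th edge. Call $v$ \emph{regular} if $y_i-y_{i+1}\ge s$ for all $i\le d+1$, and let $\kappa(R,s)$ be the probability that $o$ is not regular. Lemma \ref{lem:gaps} shows that $\kappa$ has the stated property.

\underline{Step 1: slack}. Define the score of $e=\{u,v\}$ at $v$ as $w_e-X_{u,e}+X_{v,e}$. The score of edge $i$ is $Y_i+y_{d+1}$ if $i\le d$, and $Y_i+y_d$ if $i>d$. Among all sets of at most $d$ edges at $v$, the edges of $M^*$ have the largest total score. To see this, consider three cases.
\begin{itemize}
\item If $y_d=0$, the scores equal the bids.
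\item If $y_d>0=y_{d+1}$, the first $d$ scores are at least $y_d$, and the others are at most $y_d$.
\item If $y_{d+1}>0$, the scores are nonincreasing in $i$, and edges $d$ and $d+1$ both score $y_d+y_{d+1}$.
\end{itemize}
Let the \emph{slack} at $v$ be the total score of $M^*$ at $v$ minus that of $M'$. We have shown that it is nonnegative.

Each price is at most the largest gain at the vertex that quotes it, so $\E\sum_{e=\{o,u\}}X_{u,e}<\infty$. By mass transport, the terms $X_{o,e}$ and $X_{u,e}$ cancel in expectation, both for $M^*$ and for $M'$. The expected slack at $o$ is thus $\Delta(M')$.

Call $v$ \emph{good} if it is regular and its slack is below $s$, and \emph{bad} otherwise. By Markov's inequality,
\begin{equation}\label{eq:bad}
\P(o\text{ is bad})~\le~\kappa(R,s)+\Delta(M')/s .
\end{equation}
At a regular vertex, the scores of edges $d$ and $d+1$ are equal. They are at least $s$, and they differ from every other score by at least $s$. Hence, at a good vertex, $M'$ either agrees with $M^*$ or replaces edge $d$ by edge $d+1$.

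\underline{Step 2: chains}. For a vertex $v$ with $y_{d+1}>0$, let $\alpha(v)$ and $\beta(v)$ be the other endpoints of its edges $d$ and $d+1$. The edge to $\alpha(v)$ is in $M^*$, and the edge to $\beta(v)$ is not. Let $\mathcal A_0$ be the set of all vertices. Define $\mathcal B_\ell\equiv\alpha(\mathcal A_\ell)$, $\mathcal A_{\ell+1}\equiv\beta(\mathcal B_\ell)$, and $p_\ell\equiv\P(o\in\mathcal A_\ell)$. We claim that $p_\ell\le2/\ell$.

Let $N$ be the number of $v\in\mathcal B_\ell$ with $\beta(v)=o$. Two applications of mass transport give $\E N\le\P(o\in\mathcal B_\ell)\le p_\ell$.

Now condition on the children joined to $o$ by $M^*$, together with their edges and subtrees. Since these children are found by scanning the bids downward, the other children, with their edges and subtrees, still form a Poisson process. The root quotes all of them the same price $y_d$, which is fixed by the conditioning.

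Only these other children can contribute to $N$. If $v$ contributes, it ends a chain of $\alpha$ and $\beta$ steps. The edges of this chain, followed by $\{v,o\}$, lie alternately in and out of $M^*$. So the chain never backtracks, and it stays in the subtree of $v$. All bids in that subtree are determined by the subtree, the gain of $\{v,o\}$, and the root's price $y_d$. It follows that $N$ is conditionally Poisson, with some mean $\Lambda$. Then,
\[
p_{\ell+1}~=~\E[1-e^{-\Lambda}]~\overset{(1)}{\le}~1-e^{-p_\ell}~\overset{(2)}{\le}~\frac{p_\ell}{1+p_\ell/2},
\]
where (1) holds by Jensen's inequality and $\E\Lambda=\E N\le p_\ell$, and (2) by $e^{-x}\ge(2-x)/(2+x)$ for $x\ge0$. Thus $1/p_{\ell+1}\ge1/p_\ell+1/2$, and the claim follows.

\underline{Step 3: conclusion}. Suppose that $M'$ and $M^*$ differ at $o$. Set $v_0=o$. If $o$ is good, follow $M'\triangle M^*$ along $v_1=\beta(v_0),v_2,\dots$, stopping at $v_{2\ell}$ or at the first bad vertex.

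If $v_0,\dots,v_{2\ell}$ are all good, Step 1 shows that each traversed edge has the same number, $d$ or $d+1$, at both of its endpoints. Therefore $v_{2i+1}=\alpha(v_{2i+2})$ and $v_{2i}=\beta(v_{2i+1})$ for $0\le i<\ell$, and so $o\in\mathcal A_\ell$.

Otherwise, send a unit mass from $o$ to the first bad vertex. A bad vertex meets at most four edges of $M'\triangle M^*$, and the continuation of each through good vertices is unique. It therefore receives mass at most $1+8\ell\le9\ell$. The result follows from mass transport, \eqref{eq:bad}, and Step 2.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:repair}]
Let $Z_n\equiv n^{-1}\sum_e(h_n(x_e))_+^p$, where the sum is over all host edges. By Lemma \ref{lem:potter}(b), $\E Z_n\le\int_0^1h_n^p\le C$. Let $\varepsilon\equiv1/(8p(1+\xi_-))$, and let $\mathcal G_n$, $k$, and $D_0$ be as in Lemma \ref{lem:step}. Define
\[
D_j~\equiv~\big\lceil\max\{D_0(n/j)^\varepsilon,\log R\}\big\rceil~\le~n^{1/4}.
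\]
Apply Lemma \ref{lem:step} with $D=D_j$ for $j=m,m-1,\dots,1$. This is allowed because, at step $j$, all ranks in the current partial solution are below $\max\{R,D_j^2\}\le e^{D_j}$. The result is a solution.

At most $2km$ edges are deleted from $S$. By H\"older's inequality, the sum of $h_n$ over them is at most $(2km)^{1-1/p}(nZ_n)^{1/p}$. Step $j$ adds at most $2k+1$ edges, each with $h_n(x_e)\ge-|h_n(D_j^2)|$. By Lemma \ref{lem:potter}(b),
\[
|h_n(D_j^2)|~\le~C(n/j)^{1/p}+|h_n(4\log^2R)| .
\]
The result follows from $\sum_{j\le m}(n/j)^{1/p}\le Cm(n/m)^{1/p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Fix $R$. Every subsequence has a further subsequence along which $(\Gamma_R,\pi_n\cap\Gamma_R)$, with its ranks, converges locally in distribution. The limit is a unimodular pair $(T_R,M')$, in which $M'$ has degrees at most $d$. We first bound $\Delta(M')$.

Let $w_e^n\equiv h_n(x_e)-h_n(R)$. By Lemma \ref{lem:potter}(b), the sum of $w^n_e$ over the edges of $\Gamma_R$ at a vertex is bounded in $L^2$. Hence, expected gains per vertex converge along with the local limits. By Lemma \ref{lem:prices}, the local limit of $M_n^{R,r}$ agrees with $M^*$ at the root with probability tending to one as $r\to\infty$.

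Form $S$ from $M_n^{R,r}$ by deleting all edges at vertices of degree above $d$, and then one edge from each remaining cycle. The remaining cycles are disjoint, and $\Gamma_R$ has $O(1)$ cycles of each fixed length in expectation. So their expected number is $o(n)$. Thus, $S$ is a partial solution whose expected gain and degree per vertex converge to those of $M^*$, as $n\to\infty$ and then $r\to\infty$. In this limit, Lemma \ref{lem:prices} shows that its deficiency $m$ satisfies $\E m/n\le C\log R/R$.

On $\mathcal G_n$,
\begin{align*}
\sum_{e\in S}w_e^n-\sum_{e\in\pi_n\cap\Gamma_R}w_e^n~&\overset{(1)}{\le}~\sum_{e\in S}h_n(x_e)-f_n+mh_n(R)\\
&\overset{(2)}{\le}~C\sqrt{mn(1+Z_n)}+Cm|h_n(4\log^2R)| ,
\end{align*}
where (1) holds because $w_e^n\le0$ outside $\Gamma_R$, and (2) by $h_n(R)<0$ and Lemma \ref{lem:repair} with $p=2$. The complement of $\mathcal G_n$ contributes $o(n)$ to the expectation. Taking expectations and limits, and using the Cauchy--Schwarz inequality, we get
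\[
\Delta(M')~\le~C\sqrt{\log R/R}+C\,\frac{\log R}{R}\,|H_\xi(4\log^2R)| .
\]
The right-hand side does not depend on the subsequence, and it vanishes as $R\to\infty$.

In Lemma \ref{lem:stable}, now let $R\to\infty$, then $s\downarrow0$, and then $\ell\to\infty$. This shows that $\P(M'\text{ and }M^*\text{ differ at }o)\to0$, uniformly over the subsequential limits.

Finally, $\pi_n$ agrees with $M_n^{R,r}$ at every vertex where $\pi_n\cap\Gamma_R$ does and $M_n^{R,r}$ has degree $d$. By the above and Lemma \ref{lem:prices}, the expected fraction of other vertices vanishes in the iterated limit. Each of them meets at most $2d$ edges of $\pi_n\triangle M_n^{R,r}$, plus the excess of its degree in $M_n^{R,r}$ over $d$. The expected excess vanishes as $n\to\infty$ and then $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ui}]
Choose $\gamma\in(0,1]$ with $(2+\gamma)\xi<1$. By Lemma \ref{lem:potter}(a), the edges with rank below one contribute at most $n\int_0^1\omega_n^{2+\gamma}\le Cn$. In case (H) of Lemma \ref{lem:potter}(c), the other edges also contribute at most $Cn$.

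Consider case (L). Let $m(R)$ be the number of edges of $\pi_n$ with rank at least $R$. Apply Lemma \ref{lem:repair} with $p=4$ and $S=\pi_n\cap\Gamma_R$. Since $f_n\le\sum_{e\in S}h_n(x_e)-m(R)|h_n(R)|$, on $\mathcal G_n$ either $m(R)=0$ or
\[
|h_n(R)|~\le~C\Big(\frac{n(1+Z_n)}{m(R)}\Big)^{1/4}+C|h_n(4\log^2R)| .
\]
By (L), there is a constant $R_0$ such that the last term is at most $|h_n(R)|/2$ for all $R\in[R_0,n/2]$. Hence $m(R)\le Cn(1+Z_n)|h_n(R)|^{-4}$ on this range. Integrating this tail bound gives
\[
\sum_{e\in\pi_n:\ x_e\ge1}|h_n(x_e\wedge n/2)|^3~\le~Cn(1+Z_n)\qquad\text{on }\mathcal G_n .
\]
The sum is always bounded by a fixed power of $n$, so $\mathcal G_n^c$ is negligible. The result follows from the bound on $\omega_n$ in (L).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
For $\theta=(K,R,r)$ with $3\le K\le R$, define
\[
\zeta_e(x)\equiv1[e\in M_n^{R,r}]\,1[1/K<x_e<K],\qquad \psi_e(x)\equiv\int_{x_e}^nz^{-\xi-1}\zeta_e(z,x_{-e})\,dz .
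\]
Then $0\le\psi_e\le C_\theta1[x_e<K]$, and $\psi_e$ depends only on $x_e$ and the $r$-neighborhood of $e$ in $\Gamma_R$.

\underline{Step 1: the derivatives are close}. Let
\[
\rho_n(\theta)~\equiv~\frac1n\sum_e\E\Big(\omega_n(x_e)1[e\in\pi_n]-(1-x_e/n)x_e^{-\xi}\zeta_e\Big)^2 .
\]
We claim that
\begin{equation}\label{eq:rho}
\lim_{K\to\infty}\limsup_{R\to\infty}\limsup_{r\to\infty}\limsup_{n\to\infty}\rho_n(\theta)~=~0 .
\end{equation}
The edges with $e\in\pi_n$ and $\zeta_e=1$ contribute $o(1)$ by Lemma \ref{lem:ev}. Those with $e\notin\pi_n$ and $\zeta_e=1$ contribute at most $K^{2|\xi|}\E|\pi_n\triangle M_n^{R,r}|/n$, which vanishes by Theorem \ref{thm:local}.

For the edges with $e\in\pi_n$ and $\zeta_e=0$, H\"older's inequality and Lemma \ref{lem:ui} reduce the claim to showing that their expected number, divided by $n$, vanishes. Each such edge lies in $\pi_n\triangle M_n^{R,r}$, or has rank at most $1/K$, or has rank at least $K$. The first group is covered by Theorem \ref{thm:local}, and the second has expected size at most $n/K$. For the third, apply Theorem \ref{thm:local} with $K$ in place of $R$. Since $M_n^{K,r}\subseteq\Gamma_K$, this gives
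\begin{equation}\label{eq:tight}
\lim_{K\to\infty}\limsup_{n\to\infty}\ \frac1n\E|\pi_n\setminus\Gamma_K|~=~0 ,
\end{equation}
and \eqref{eq:rho} follows.

\underline{Step 2: the martingales are close}. Give the edges independent uniform times $t_e\in(0,1)$. Let $\mathcal F_e$ be generated by all of the times and by the ranks of the edges $e'$ with $t_{e'}\le t_e$. Define $\mathcal F_{e-}$ in the same way, with $t_{e'}<t_e$. Let
\[
I_e\equiv\E[f_n|\mathcal F_e]-\E[f_n|\mathcal F_{e-}],\qquad\tilde I_e\equiv\E[\psi_e|\mathcal F_e]-\E[\psi_e|\mathcal F_{e-}].
\]
Ordered by time, both are martingale differences, and $\sum_eI_e=f_n-\E f_n$. Let $\Var_e$ denote the variance over $x_e$ alone. Then,
\begin{equation}\label{eq:close}
\E\Big(f_n-\E f_n-\sum_e\tilde I_e\Big)^2\overset{(1)}{=}\sum_e\E(I_e-\tilde I_e)^2\overset{(2)}{\le}\sum_e\E\Var_e(f_n-\psi_e)\overset{(3)}{\le}16n\rho_n(\theta),
\end{equation}
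where (1) holds by orthogonality, (2) by the independence of the ranks and Jensen's inequality, and (3) by \eqref{eq:hardy}.

\underline{Step 3: the local martingale is Gaussian}. Fix $\theta$, on which the constants in this step may depend. Let $G_e\equiv\E[\psi_e|\mathcal F_e]$. We have $0\le G_e\le C1[x_e<K]$ and $0\le\E[\psi_e|\mathcal F_{e-}]\le C/n$. Hence $|\tilde I_e|\le C$, and $\sum_e\tilde I_e^2-\sum_eG_e^2$ is bounded in $L^1$.

Let $x'$ and $x''$ be independent copies of $x$. Let $x'^{,e}$ equal $x$ on the edges with time at most $t_e$ and equal $x'$ elsewhere, and define $x''^{,e}$ likewise. Then
\[
\sum_eG_e^2=\E[\Phi\,|\,x,t],\qquad\text{where }\Phi\equiv\sum_e\psi_e(x'^{,e})\psi_e(x''^{,e}).
\]
Let $\hat\Gamma$ be the graph of edges with $\min\{x_e,x_e',x_e''\}<R$, marked by $(x_e,x'_e,x''_e,t_e)$. Each host edge belongs to $\hat\Gamma$ independently, with probability asymptotic to $3R/n$. The terms of $\Phi$ are bounded, vanish outside $\hat\Gamma$, and depend on marked $r$-neighborhoods in $\hat\Gamma$. These neighborhoods converge in total variation, and so $\E\Phi/n$ converges to some $\sigma_\theta^2$. This limit depends on $F$ only through $\xi$.

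Resampling the mark of one edge changes $\Phi$ only if that edge is in $\hat\Gamma$ before or after, which has probability $O(1/n)$. The change is then at most $C$ times the number of edges of $\hat\Gamma$ within distance $r+1$ of it, counting the edge itself. This number does not depend on the resampled mark, and it has a bounded second moment. The Efron--Stein inequality thus gives $\Var\Phi=O(n)$.

It follows that $n^{-1}\sum_e\tilde I_e^2\to\sigma_\theta^2$ in $L^1$. The martingale central limit theorem \citep[Theorem 3.2]{hallheyde} then shows that $n^{-1/2}\sum_e\tilde I_e\overset{d}{\to}N(0,\sigma_\theta^2)$. The variances converge as well.

\underline{Step 4: passing to the limit}. By \eqref{eq:rho}, we can choose $\theta_i$ with $\limsup_n\rho_n(\theta_i)\to0$. By \eqref{eq:close} and Step 3,
\[
\limsup_{n\to\infty}\big|\sqrt{\Var(f_n)/n}-\sigma_{\theta_i}\big|~\to~0\quad\text{as }i\to\infty.
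\]
So $\sigma_{\theta_i}$ converges to a finite $\sigma$, and $\Var(f_n)/n\to\sigma^2$. By \eqref{eq:close} again, $(f_n-\E f_n)/\sqrt n\overset{d}{\to}N(0,\sigma^2)$. For two distributions with the same $\xi$, we can use the same $\theta_i$. Hence, $\sigma$ depends on $F$ only through $\xi$.

\underline{Step 5: $\sigma>0$}. Let $\phi_n(z)\equiv\P(e\in\pi_n|x_e=z)$ and $g_n(z)\equiv\E[f_n|x_e=z]$. By symmetry, $\int_0^n\phi_n=n\P(e\in\pi_n)\ge1$. By \eqref{eq:tight}, we can fix $K$ such that $\int_K^n\phi_n\le1/2$ for all large $n$. Since $\phi_n\le1$, we get $\int_{1/4}^K\phi_n\ge1/4$. By Lemma \ref{lem:ev},
\[
g_n(1/4)-g_n(K)~=~\int_{1/4}^K|h_n'|\,\phi_n~\ge~c .
\]
As $g_n$ is nonincreasing, $\Var g_n(x_e)\ge c^2\,\P(x_e<1/4)\P(x_e>K)\ge c'/n$. The variables $g_n(x_e)-\E f_n$ are orthogonal projections of $f_n$ onto mutually orthogonal subspaces, and there are at least $n(n-1)/2$ of them. Therefore $\Var f_n\ge c'(n-1)/2$.
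\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:t}]
The ratio $\sqrt J(\bar L-\E L_n)/\hat s$ is unchanged if each observation $L$ is replaced by $(L-\E L_n)/(\sigma a_n\sqrt n)$ and $\E L_n$ by zero. The result follows from Theorem \ref{thm:clt} and the continuous mapping theorem.
\end{proof}

\subsection{Auxiliary results}\label{sec:aux}

\begin{lemma}\label{lem:potter}
Fix $\delta>0$. Under Assumption \ref{ass:F}, with constants that may depend on $\delta$:
\begin{enumerate}[(a)]
\item $c\,x^{-\xi}\min\{x^\delta,x^{-\delta}\}\le\omega_n(x)\le Cx^{-\xi}\max\{x^\delta,x^{-\delta}\}$ on $(0,n/2]$.
\item $h_n(x)\le Cx^{-\xi_+-\delta}$ on $(0,1]$, and $|h_n(x)|\le Cx^{\xi_-+\delta}$ on $[1,n/2]$.
\item At least one of the following holds for all large $n$.
\begin{enumerate}
\item[(H)] $\omega_n\le C$ on $[1,n)$.
\item[(L)] $\xi\le0$ and $\omega_n(x)\le C(1+|h_n(x\wedge n/2)|)$ on $[1,n)$. Moreover, $|h_n(R)|\ge c\log R$ on $[1,n/2]$, and $|h_n(4\log^2R)|/|h_n(R)|\to0$ as $R\to\infty$, uniformly in $n\ge2R$.
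\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
Potter's bounds \citep[Theorem 1.5.6]{bgt} apply to $q$ on all of $(0,1/2]$, since $q$ is continuous and positive there. This gives (a), and (b) follows from \eqref{eq:hint}.

We turn to (c). As $q$ is bounded on $[1/2,1)$, we have $\omega_n\le C\omega_n(n/2)$ on $[n/2,n)$. If $\xi>0$, (H) follows from (a). If $\xi=0$ and $q$ is nonincreasing near zero, then $q(u)\le Cq(1/n)$ for all $u\ge1/n$, which is (H).

In the remaining cases, either $\xi<0$, or $\xi=0$ and $q$ is nondecreasing near zero. In both, $\omega_n(x)\ge c\,x^{|\xi|/2}$ on $[1,n/2]$. By \eqref{eq:hint}, $|h_n(R)|\ge c\log R$ on this range and, when $\xi<0$, $|h_n(R)|\ge cR^{|\xi|/2}$ for $R\ge2$. Part (b) with $\delta=1/4$ gives $|h_n(4\log^2R)|\le C(\log R)^{2|\xi|+1/2}$, and the claim about the ratio follows. Finally, for $x\in[2,n/2]$, Potter's bounds and \eqref{eq:hint} give $\omega_n(x)\le C\inf_{[x/2,x]}\omega_n\le C|h_n(x)|$. This completes the proof of (L).
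\end{proof}

\begin{lemma}\label{lem:gaps}
The probability $\kappa(R,s)$ that the root of $T_R$ is not regular satisfies $\lim_{s\downarrow0}\limsup_{R\to\infty}\kappa(R,s)=0$.
\end{lemma}
\begin{proof}
Let $\bar\mu(t)\equiv\mu((t,\infty))$ and $\nu(y)\equiv\E\bar\mu(y+X)$, where $X$ is the price quoted by a child. The positive bids at the root form a Poisson process with continuous tail function $\nu$. We may therefore write $\nu(Y_i)=\tau_i$ whenever $\tau_i<\nu(0)$, where $\tau_1<\tau_2<\cdots$ are the arrival times of a unit-rate Poisson process.

For $t\in(0,\bar w)$, $\bar\mu(t)$ is the rank of an edge with gain $t$. Hence $-\bar\mu'(t)/\bar\mu(t)=\bar\mu(t)^\xi$. Fix $\eta>0$. If $\xi\le0$, set $z=0$ and $B=\eta^\xi$. If $\xi>0$, fix $z>0$ and set $B=1/(\xi z)$. In both cases, $\bar\mu(t)^\xi\le B$ whenever $t\ge z$ and $\bar\mu(t)\ge\eta$. It follows that $\bar\mu(t)\le e^{sB}(\eta+\bar\mu(t+s))$ for $t\ge z$, and so
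\[
\nu(y)~\le~e^{sB}\big(\eta+\nu(y+s)\big)\qquad\text{for all }y\ge z .
\]
If $Y_{d+2}>z$ and $Y_i-Y_{i+1}<s$ for some $i\le d+1$, this gives $\tau_{i+1}\le e^{sB}(\eta+\tau_i)$. Therefore,
\[
\kappa(R,s)~\le~\P\big(\tau_{d+2}\ge\nu(z)\big)+\sum_{i\le d+1}\P\big(\tau_{i+1}\le e^{sB}(\eta+\tau_i)\big).
\]
The sum does not depend on $R$, and it vanishes as $s\downarrow0$ and then $\eta\downarrow0$.

It remains to bound the first term. If $\xi\le0$, then $\nu(0)\to\infty$ as $R\to\infty$, by the proof of Lemma \ref{lem:prices}. If $\xi>0$, note that $X\le z$ whenever no bid at the quoting vertex exceeds $z$. Thus,
\[
\nu(z)~\ge~\P(X\le z)\,\bar\mu(2z)~\ge~e^{-\nu(z)}(2\xi z+R^{-\xi})^{-1/\xi}.
\]
So $\liminf_R\nu(z)\to\infty$ as $z\downarrow0$, and the result follows.
\end{proof}

\begin{lemma}\label{lem:step}
Fix $\varepsilon\in(0,1/8]$ and let $k\equiv\lceil1/\varepsilon\rceil+1$. There are a constant $D_0$ and events $\mathcal G_n$, with $\P(\mathcal G_n^c)=O(n^{-A})$ for every $A$, such that the following holds on $\mathcal G_n$. Let $1\le j\le n$, and let $D$ be an integer with $D_0(n/j)^\varepsilon\le D\le n^{1/4}$. Then any partial solution $S\subseteq\Gamma_{e^D}$ with deficiency $j$ can be turned into one with deficiency $j-1$ by adding at most $2k+1$ edges of $\Gamma_{D^2}$ and deleting at most $2k$ edges.
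\end{lemma}
\begin{proof}
There are at most $n^2$ pairs $(j,D)$. It thus suffices to fix one and show that the claim fails with probability $O(n^{-A})$, uniformly in the pair. We take $D_0$ large in terms of $\varepsilon$.

\underline{Step 1: expansion}. For a vertex set $B$, let $N(B)$ be the set of its $\Gamma_D$-neighbors outside $B$. In the assignment problem, we consider only sets contained in one side. Let $s_0\equiv\min\{\lceil j/2\rceil,\lfloor n/D\rfloor\}$.

If $|B|=s\le n/D$, then $|N(B)|$ is binomial with mean at least $Ds/2$. By Chernoff's bound, $\P(|N(B)|<Ds/4)\le e^{-Ds/16}$. For $s\ge s_0$, the number of such sets is at most $(2en/s)^s\le e^{Ds/32}$, because $n/s\le\max\{2n/j,2D\}$. Since $Ds_0\ge n^\varepsilon/2$, except with probability $n\exp(-n^\varepsilon/64)$,
\begin{equation}\label{eq:expand}
|N(B)|~\ge~D|B|/4\qquad\text{whenever }s_0\le|B|\le n/D .
\end{equation}

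\underline{Step 2: rotations}. Complete $S$ to a solution by a fixed rule. Call the $j$ added edges \emph{virtual} and the others \emph{real}. An \emph{open solution} is a solution with one edge removed, and its \emph{ends} are the endpoints of that edge. Removing one virtual edge gives an open solution $P$ with $j-1$ virtual edges and ends $u$ and $v$.

A \emph{rotation} at $v$ with pivot $z$ adds the host edge $\{v,z\}$ and deletes an edge $\{z,z'\}$, producing an open solution with ends $u$ and $z'$. For matchings, $z'$ is the partner of $z$, and we forbid $z=u$. For the TSP, $P$ is a path, $z'$ is the neighbor of $z$ in the direction of $v$, and we forbid the path neighbor of $v$ as a pivot.

A rotation is \emph{virtual} if it deletes a virtual edge and declares the added edge virtual. It is \emph{real} if it adds an edge of $\Gamma_D$ as a real edge. If a real rotation in the construction below deletes a virtual edge, the real edges form a partial solution with deficiency $j-1$, and we are done. We therefore assume that this does not happen, so that there are always $j-1$ virtual edges.

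Keep $u$ fixed. Let $B_i$ be the set of ends that can be reached by at most one virtual rotation followed by at most $i$ real ones. Each virtual edge of $P$ supplies a different element of $B_0$, and $v\in B_0$. Hence $|B_0|\ge\max\{1,j-1\}\ge j/2$.

Let $i<k$, and take $B\subseteq B_i$ of size $\min\{|B_i|,\lfloor n/D\rfloor\}$. For each $y\in B$, fix an open solution that reaches $y$. Its rotations have changed the edges at no more than $3(k+1)$ vertices, and one further pivot may be forbidden. Every other $\Gamma_D$-neighbor $z$ of $y$ is the pivot of a real rotation that puts a $P$-neighbor of $z$ into $B_{i+1}$. Each vertex has at most two $P$-neighbors, and so \eqref{eq:expand} gives
\[
|B_{i+1}|~\ge~\frac{|N(B)|-(3k+4)|B|}2~\ge~\frac D{16}\min\{|B_i|,\lfloor n/D\rfloor\}.
\]
Since $(D/16)^{k-1}j/2\ge n$, we get $|B_{k-1}|\ge\lfloor n/D\rfloor$, and then $|B_k|\ge n/32$.

For each $y\in B_k$, now fix an open solution with ends $u$ and $y$. Repeat the argument with $y$ held fixed and $u$ moving. In this way, we obtain at least $(n/32)^2/2$ host edges, each of which joins the ends of an open solution reached with at most $2k$ real rotations. At least $n^2/4096$ of them lie outside $S$, and we call these \emph{closing} edges. If some closing edge belongs to $\Gamma_{D^2}$, adding it as a real edge proves the claim for $S$.

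\underline{Step 3: union bound}. Fix $S$. With all choices in Step 2 made by fixed rules, the closing edges are determined by $S$ and the edge set of $\Gamma_D$. Condition on this edge set and on the ranks of the edges of $S$, and suppose that \eqref{eq:expand} holds. If no closing edge lies in $\Gamma_D$, their ranks are independent and uniform on $(D,n)$. The conditional probability that none lies in $\Gamma_{D^2}$ is thus at most
\[
\Big(1-\frac{D^2}{2n}\Big)^{n^2/4096}~\le~e^{-D^2n/8192}.
\]
On the other hand, summing over all partial solutions,
\[
\sum_S\P(S\subseteq\Gamma_{e^D})~\le~\sum_{i\le n}\frac{n^{2i}}{i!}\Big(\frac{e^D}n\Big)^i~\le~e^{(D+1)n}.
\]
For $D_0$ large, the product of these two bounds is at most $e^{-n}$. Together with Step 1, this completes the proof.
\end{proof}

\end{document}
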